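\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ch}{{\rm ch}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\INC}{{\rm INC}_{\rm chr}}
\newcommand{\Sk}{{\rm Sk}}
\newcommand{\Rang}{{\rm Rang}}
\newcommand{\edge}{{\rm edge}}
\newcommand{\rest}{{\restriction}}
\newcommand{\when}{\underline{when}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cS}{{\mathscr S}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}:}

\begin{document}

\title{Incompactness for chromatic number in ZFC, at $\aleph_2$ and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that some graph with $\aleph_2$ nodes has chromatic number
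$\aleph_1$ although all its smaller subgraphs are countably chromatic. The
same holds for every $\aleph_n$, $n\ge2$. More generally, for every regular
uncountable $\lambda$ below the first weakly inaccessible cardinal, there is
an $\aleph_1$-chromatic graph with $\cf([\lambda]^{\aleph_0},\subseteq)$ nodes
whose subgraphs with $<\lambda$ nodes are countably chromatic. No
non-reflecting stationary set is needed.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\bigskip

\noindent\S0\quad Introduction

\S(0A)\quad The questions and results

\S(0B)\quad Preliminaries
\medskip

\noindent\S1\quad From a regular cardinal to its successor
\begin{enumerate}
\item[{}] [Incompactness passes from a regular $\theta$ to $\theta^+$.
Starting with the complete graph on $\omega_1$, this settles $\aleph_2$ and
all the $\aleph_n$.]
\end{enumerate}
\medskip

\noindent\S2\quad From a stationary set of countable sets
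\begin{enumerate}
\item[{}] [Using countable elementary submodels as nodes, we pass all
singular cardinals below the first weakly inaccessible.]
\end{enumerate}

\section{Introduction}

\subsection{The questions and results}\

A graph is \emph{countably chromatic} if its chromatic number is
$\le\aleph_0$. Erd\H{o}s and Hajnal \cite{EH68} showed that the compactness
theorem of de Bruijn and Erd\H{o}s \cite{dBE} fails for this property: for
each $n$ there is an uncountably chromatic graph with $\beth_n^+$ nodes whose
smaller subgraphs are all countably chromatic. Under CH the case $n=1$ has
$\aleph_2$ nodes. Two questions arise from their work.
\begin{enumerate}
\item[$(*)_1$] Does ZFC alone give an uncountably chromatic graph with
$\aleph_2$ nodes whose smaller subgraphs are countably chromatic?
\item[$(*)_2$] For which $\lambda$ does ZFC give an uncountably chromatic
graph, of any size, whose subgraphs with $<\lambda$ nodes are countably
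chromatic?
\end{enumerate}

The examples for $(*)_1$ known to us are all obtained by forcing or from an
additional assumption. Such assumptions include CH, Martin's Axiom with
$2^{\aleph_0}=\aleph_2$, square principles, and the existence of a
non-reflecting stationary set; see the list in \cite[\S2.1]{LR} and the survey
\cite[\S4.4]{Ho}. In particular, Todor\v{c}evi\'c \cite{To83} and Shelah
\cite{Sh1006} derive incompactness at a regular $\lambda$ from a
non-reflecting stationary subset of $S^\lambda_{\aleph_0}$. The graph of
\cite{Sh1006} has $\lambda^{\aleph_0}$ nodes. We also recall a ZFC theorem of
Todor\v{c}evi\'c \cite{To97} that the graph of eventually different functions
from $\omega_2$ to $\omega$ is uncountably chromatic. That graph has
$2^{\aleph_2}$ nodes; we quote the result from memory and have not compared
its proof with ours.

For $(*)_2$, Shelah \cite{Sh1018} reaches every $\lambda$ below the first
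fixed point of the $\aleph$ function, using the almost free families of
Magidor and Shelah \cite{MS}. That route ends there, since by \cite{MS} it is
consistent, relative to large cardinals, that no such families exist further
up.

We answer $(*)_1$ positively.

\begin{theorem}\label{main1}
For $2\le n<\omega$ there is a graph with $\aleph_n$ nodes and chromatic
number $\aleph_1$, all of whose subgraphs with $<\aleph_n$ nodes are countably
chromatic.
\end{theorem}

The value $\aleph_1$ cannot be raised at $\aleph_2$ in ZFC, granted the
consistency of large cardinals: in the model of Foreman and Laver \cite{FL},
no graph as in $(*)_1$ has chromatic number $\aleph_2$.

For $(*)_2$ we go past the first fixed point, to the first large cardinal.

\begin{theorem}\label{main2}
Let $\lambda$ be regular and uncountable, with no weakly inaccessible cardinal
$\le\lambda$. There is a graph with $\cf([\lambda]^{\aleph_0},\subseteq)$
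nodes and chromatic number $\aleph_1$, all of whose subgraphs with $<\lambda$
nodes are countably chromatic.
\end{theorem}

So for these $\lambda$ and countably many colours, the non-reflecting
stationary set can be deleted from the hypotheses of the main theorem of
\cite{Sh1006}. Some restriction on $\lambda$ is necessary, because there is no
such graph if $\lambda$ is at least a strongly compact cardinal. The graph of
Theorem \ref{main2} has exactly $\lambda$ nodes when
$\cf([\lambda]^{\aleph_0},\subseteq)=\lambda$, for instance under GCH. We do
not prove that $\lambda$ nodes always suffice, and we do not treat uncountably
many colours.

Several ingredients are classical. Colouring by initial segments of reals
comes from \cite{EH68}. Pressing down on ladders to prevent a decomposition
into countably many discrete pieces goes back to Stone \cite{St}, and a
related decomposition appears in \cite[\S2]{Sh1006}. The case distinction in
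\S1 is modelled on Sierpi\'nski's partition of $\omega_1\times\omega_1$. The
outline of \S2 follows Ulam's proof \cite{Ul} that successor cardinals carry
no measure, with end-extensions of countable models, as in the strong forms of
Chang's conjecture, in place of the measure.

\subsection{Preliminaries}\

We write $\ch(G)$ for the chromatic number of $G$, and $S^\lambda_{\aleph_0}$
for the set of $\delta<\lambda$ of cofinality $\aleph_0$. Colourings of graphs
are always proper. The following notation is from \cite{Sh1006}.

\begin{definition}\label{inc}
1) $\INC(\lambda,\aleph_0)$ says that some graph with $\lambda$ nodes is
uncountably chromatic, while its subgraphs with $<\lambda$ nodes are countably
chromatic.

\noindent
2) $\INC(\mu,\lambda,\aleph_0)$ says that some uncountably chromatic graph
with $\le\mu$ nodes is the union of an increasing continuous sequence
$\langle G_\gamma:\gamma<\lambda\rangle$ of countably chromatic induced
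subgraphs.
\end{definition}

Fix $\cA\subseteq{}^\omega2$ of cardinality $\aleph_1$. For $r\ne s$ in $\cA$
let $\Delta(r,s)=\min\{m:r(m)\ne s(m)\}$.

\begin{definition}\label{graded}
1) A \emph{graded graph} is a pair $(X,\bar R)$, where
$\bar R=\langle R_m:m<\omega\rangle$ is a $\subseteq$-decreasing sequence of
symmetric irreflexive relations on $X$.

\noindent
2) $Y\subseteq X$ is \emph{$m$-independent} if no two of its members are
$R_m$-related. It is \emph{$\sigma$-independent} if it is a union of countably
many sets, each $m$-independent for some $m$.

\noindent
3) $G(X,\bar R)$ is the graph with set of nodes $X\times\cA$, in which $(x,r)$
and $(y,s)$ are joined iff $r\ne s$ and $x\,R_{\Delta(r,s)}\,y$.
\end{definition}

Note that $(x,r)\mapsto x$ is a homomorphism from $G(X,\bar R)$ to the graph
$(X,R_0)$.

\begin{claim}\label{reals}
Let $(X,\bar R)$ be a graded graph and $Y\subseteq X$. Then
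$G(X,\bar R)\rest(Y\times\cA)$ is countably chromatic iff $Y$ is
$\sigma$-independent.
\end{claim}

\begin{proof}
Suppose $Y=\bigcup_nY_n$, where $Y_n$ is $m_n$-independent. Give $(x,r)$ the
colour $(n,r\rest m_n)$, where $n$ is least with $x\in Y_n$. If $(x,r)$ and
$(y,s)$ both get this colour and $r\ne s$, then $\Delta(r,s)\ge m_n$. Hence
$R_{\Delta(r,s)}\subseteq R_{m_n}$, and the two nodes are not joined.

Conversely, let $\mathbf c:Y\times\cA\to\omega$ be a colouring. For $n<\omega$
and $\rho\in{}^{<\omega}2$, let $Y_{n,\rho}$ consist of those $x\in Y$ for
which there are $r_0,r_1\in\cA$ such that, for $\ell=0,1$, the real $r_\ell$
extends $\rho^\frown\langle\ell\rangle$ and $\mathbf c(x,r_\ell)=n$. These sets
cover $Y$, because $\cA$ is uncountable. If $x,y\in Y_{n,\rho}$, take $r_0$
from the witness for $x$ and $r_1$ from the witness for $y$. Then $(x,r_0)$
and $(y,r_1)$ have the same colour, and $\Delta(r_0,r_1)$ is the length $m$ of
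$\rho$. So $x\,R_m\,y$ fails, and $Y_{n,\rho}$ is $m$-independent.
\end{proof}

\section{From a regular cardinal to its successor}

\begin{claim}\label{step}
There are a graph $G$ witnessing $\INC(\lambda,\aleph_0)$ and a homomorphism
from $G$ to $H$ \when:
\begin{enumerate}
\item[$\boxplus$] $(a)\quad\theta$ is regular and uncountable, and
$\lambda=\theta^+$
\item[{}] $(b)\quad H$ is a graph with set of nodes $\theta$, and
$\ch(H)>\aleph_0$
\item[{}] $(c)\quad\ch(H\rest\varepsilon)\le\aleph_0$ for every
$\varepsilon<\theta$.
\end{enumerate}
\end{claim}

\begin{proof}
\step{Stage A} Let $S=S^\lambda_{\aleph_0}$. For $\delta\in S$ choose an
increasing sequence $\eta_\delta=\langle\eta_\delta(k):k<\omega\rangle$ with
limit $\delta$. For $\beta<\lambda$ choose a $\subseteq$-increasing continuous
sequence $\langle A^\beta_\varepsilon:\varepsilon<\theta\rangle$ of sets of
cardinality $<\theta$ with union $\beta$. For $\varepsilon<\theta$ choose a
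colouring $\mathbf c_\varepsilon:\varepsilon\to\omega$ of
$H\rest\varepsilon$.

Call $\delta,\delta'\in S$ \emph{$\varepsilon$-far} if there are
$\beta<\beta'$, one of them in $\Rang(\eta_\delta)$ and the other in
$\Rang(\eta_{\delta'})$, such that $\beta\notin A^{\beta'}_\varepsilon$.

\step{Stage B} Let $X=\theta\times S$. Put $(\xi,\delta)\,R_m\,(\xi',\delta')$
iff:
\begin{enumerate}
\item[$\odot$] $(a)\quad\{\xi,\xi'\}\in\edge(H)$
\item[{}] $(b)\quad\eta_\delta\rest m=\eta_{\delta'}\rest m$
\item[{}] $(c)\quad\delta,\delta'$ are $\max\{\xi,\xi'\}$-far.
\end{enumerate}
This defines a graded graph. Let $G=G(X,\bar R)$. It has $\lambda$ nodes, and
$((\xi,\delta),r)\mapsto\xi$ is a homomorphism to $H$.

\step{Stage C} Subgraphs with $<\lambda$ nodes are countably chromatic.

By Claim \ref{reals} and the regularity of $\lambda$, it suffices to fix
$\gamma<\lambda$ and show that $Y=\theta\times(S\cap\gamma)$ is
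$\sigma$-independent. Let
\[
E=\{\varepsilon<\theta:A^\gamma_\varepsilon\cap\beta\subseteq
A^\beta_\varepsilon\text{ for every }\beta\in A^\gamma_\varepsilon\}.
\]
Then $E$ is unbounded in $\theta$.

\noindent
[Why? Given $\varepsilon_0$, use the regularity of $\theta$ to choose
$\varepsilon_{n+1}>\varepsilon_n$ such that
$A^\gamma_{\varepsilon_n}\cap\beta\subseteq A^\beta_{\varepsilon_{n+1}}$ for
all $\beta\in A^\gamma_{\varepsilon_n}$. By continuity,
$\sup_n\varepsilon_n\in E$.]

For $\beta<\gamma$ let
$h(\beta)=\min\{\varepsilon\in E:\beta\in A^\gamma_\varepsilon\}$. The set $Y$
is the union of
\[
Y_*=\{(\xi,\delta)\in Y:h(\eta_\delta(k))\le\xi\text{ for all }k<\omega\}
\]
and of the sets
\[
Y_{k,n}=\{(\xi,\delta)\in Y:\xi<h(\eta_\delta(k))\text{ and }
\mathbf c_{h(\eta_\delta(k))}(\xi)=n\}\qquad(k,n<\omega).
\]
We check two statements.
\begin{enumerate}
\item[$\oplus_1$] $Y_*$ is $0$-independent.
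\end{enumerate}
[Why? Let $(\xi,\delta),(\xi',\delta')\in Y_*$, and let $\beta<\beta'$ belong
to $\Rang(\eta_\delta)\cup\Rang(\eta_{\delta'})$. Put
$\varepsilon=\max\{h(\beta),h(\beta')\}$. Then $\varepsilon\in E$,
$\varepsilon\le\max\{\xi,\xi'\}$ and $\beta,\beta'\in A^\gamma_\varepsilon$.
Hence $\beta\in A^{\beta'}_\varepsilon\subseteq A^{\beta'}_{\max\{\xi,\xi'\}}$,
so $\odot(c)$ fails.]
\begin{enumerate}
\item[$\oplus_2$] $Y_{k,n}$ is $(k+1)$-independent.
\end{enumerate}
[Why? Suppose $(\xi,\delta),(\xi',\delta')\in Y_{k,n}$ satisfy $\odot(b)$ for
$m=k+1$. Then $h(\eta_\delta(k))$ and $h(\eta_{\delta'}(k))$ are the same
ordinal $\varepsilon$. We have $\xi,\xi'<\varepsilon$ and
$\mathbf c_\varepsilon(\xi)=n=\mathbf c_\varepsilon(\xi')$, so $\odot(a)$
fails.]

Thus $Y$ is $\sigma$-independent.

\step{Stage D} $G$ is uncountably chromatic.

Otherwise, by Claim \ref{reals}, $X=\bigcup_nX_n$ with $X_n$ being
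$m_n$-independent. For each $\delta\in S$ the sets
$\{\xi:(\xi,\delta)\in X_n\}$ cover $\theta$. By $\boxplus(b)$ one of them, say
the one with index $n_\delta$, contains an edge $\{\xi_\delta,\xi'_\delta\}$ of
$H$. As $\theta<\lambda$, the triple $(n_\delta,\xi_\delta,\xi'_\delta)$ has a
constant value $(n,\xi,\xi')$ on a stationary subset of $S$. Applying Fodor's
lemma $m_n$ times, shrink this subset to a stationary $T$ on which
$\eta_\delta\rest m_n$ is constant too.

Since $T$ is unbounded in $\lambda$, we can choose $\delta_i\in T$ and
$\beta_i\in\Rang(\eta_{\delta_i})$ for $i<\theta$, with the $\beta_i$ strictly
increasing. Then choose $\delta'\in T$ and $\beta'\in\Rang(\eta_{\delta'})$
with $\beta'$ above all the $\beta_i$. The set $A^{\beta'}_{\max\{\xi,\xi'\}}$
has cardinality $<\theta$, so it omits some $\beta_i$. For this $i$, the pairs
$(\xi,\delta_i)$ and $(\xi',\delta')$ lie in $X_n$ and are $R_{m_n}$-related.
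This is a contradiction.
\end{proof}

\begin{conclusion}\label{alephn}
1) For regular $\theta$, $\INC(\theta,\aleph_0)$ implies
$\INC(\theta^+,\aleph_0)$.

\noindent
2) Let $H$ be any graph with $\aleph_1$ nodes and chromatic number $\aleph_1$.
For $2\le n<\omega$, some graph witnessing $\INC(\aleph_n,\aleph_0)$ has a
homomorphism to $H$. In particular, Theorem \ref{main1} holds.

\noindent
3) The graph in Theorem \ref{main1} can be chosen with no odd cycle shorter
than a prescribed finite length.
\end{conclusion}

\begin{proof}
Part (1) is Claim \ref{step}, applied to a witness whose set of nodes is
$\theta$. For part (2), note that $H$ witnesses $\INC(\aleph_1,\aleph_0)$.
Apply Claim \ref{step} $n-1$ times and compose the homomorphisms. The
resulting graph is uncountably chromatic, and its chromatic number is at most
$\ch(H)=\aleph_1$. The complete graph on $\omega_1$ can serve as $H$.

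For part (3), Erd\H{o}s and Hajnal \cite{EH66} constructed, for each finite
$j$, a graph with $\aleph_1$ nodes, chromatic number $\aleph_1$ and no odd
cycle of length $\le j$. Use it as $H$. The homomorphic image of an odd cycle
contains an odd cycle that is no longer.
\end{proof}

\section{From a stationary set of countable sets}

We use two theorems of Shelah. The second serves only to reduce the number of
nodes from $\lambda^{\aleph_0}$ to $\cf([\lambda]^{\aleph_0},\subseteq)$.

\begin{fact}\label{facts}
1) {\rm(\cite[Ch.~II, \S1]{Shg})} For every singular $\nu$ there are an
increasing sequence $\langle\nu_i:i<\cf(\nu)\rangle$ of regular uncountable
cardinals with limit $\nu$, and a sequence $\langle f_\beta:\beta<\nu^+\rangle$
that is $<^*$-increasing and $<^*$-cofinal in $\prod_i\nu_i$. Here $f<^*g$
means that $f(i)<g(i)$ for all large enough $i<\cf(\nu)$. Such a pair of
sequences is called a scale for $\nu$.

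\noindent
2) {\rm(\cite[\S2]{Sh420})} For uncountable $\lambda$, the set
$[\lambda]^{\aleph_0}$ has a stationary subset of cardinality
$\cf([\lambda]^{\aleph_0},\subseteq)$.
\end{fact}

\begin{claim}\label{models}
$\INC(|\cS|,\lambda,\aleph_0)$ is witnessed by a graph with $|\cS|$ nodes and
chromatic number $\aleph_1$ \when:
\begin{enumerate}
\item[$\boxplus$] $(a)\quad\lambda$ is regular and uncountable
\item[{}] $(b)\quad$every regular uncountable $\theta\le\lambda$ is a
successor cardinal
\item[{}] $(c)\quad\cS\subseteq[\lambda]^{\aleph_0}$ is stationary.
\end{enumerate}
\end{claim}

\begin{proof}
\step{Stage A} Let
$\mathfrak B=(\mathscr H((2^\lambda)^+),\in,\lhd,\lambda)$, where $\lhd$ is a
well ordering of $\mathscr H((2^\lambda)^+)$. Write $\Sk(u)$ for the Skolem
hull of $u$ in $\mathfrak B$. Discarding a non-stationary part of $\cS$ leaves
the stationary set
\[
X=\{x\in\cS:\Sk(x)\cap\lambda=x\}.
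\]
For $x\in X$ fix a list $\langle\alpha_{x,k}:k<\omega\rangle$ of $x$. For
regular uncountable $\theta\le\lambda$ let $\delta_\theta(x)=\sup(x\cap\theta)$.
This ordinal is below $\theta$, and it is strictly above every member of
$x\cap\theta$.

Let $\theta\in x\cup\{\lambda\}$ be a regular uncountable cardinal. We say that
$\beta$ \emph{continues $x$ at $\theta$} if
\[
x\cap\theta\subseteq\beta<\theta\qquad\text{and}\qquad
\Sk(x\cup\{\beta\})\cap\beta\subseteq x.
\]
We say that $x,y\in X$ are \emph{apart at $\theta$} if no ordinal continues
both of them at $\theta$. We record two properties.
\begin{enumerate}
\item[$(*)_3$] If $\beta$ continues $x$ at $\theta=\nu^+$, then
$\Sk(x\cup\{\beta\})\cap\nu\subseteq x$.
\end{enumerate}
[Why? We have $\nu\in x\cap\theta$, so $\nu<\beta$.]
\begin{enumerate}
\item[$(*)_4$] $x,y$ are apart at $\aleph_1$ iff
$\delta_{\aleph_1}(x)\ne\delta_{\aleph_1}(y)$.
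\end{enumerate}
[Why? A countable ordinal $\beta$ is included in $\Sk(x\cup\{\beta\})$. So
$x\cap\omega_1$ is the unique ordinal continuing $x$ at $\aleph_1$.]

\step{Stage B} Let $\Theta_m(x)$ be the set of regular uncountable cardinals in
$\{\aleph_1,\lambda\}\cup\{\alpha_{x,k}:k<m\}$. Put $x\,R_m\,y$ iff:
\begin{enumerate}
\item[$\odot$] $(a)\quad\alpha_{x,k}=\alpha_{y,k}$ for all $k<m$
\item[{}] $(b)\quad x,y$ are apart at every $\theta\in\Theta_m(x)$.
\end{enumerate}
Clause $(a)$ gives $\Theta_m(x)=\Theta_m(y)$, so $R_m$ is symmetric. It is
irreflexive by $(*)_4$. Thus $(X,\bar R)$ is a graded graph. Let
$G=G(X,\bar R)$. By $(*)_4$ the map $(x,r)\mapsto\delta_{\aleph_1}(x)$ is a
colouring, so $\ch(G)\le\aleph_1$. Also $G$ has at most $|\cS|$ nodes, and we
may add isolated nodes to make the number exactly $|\cS|$.

The sets $Y_\gamma=\{x\in X:\sup(x)<\gamma\}$, for $\gamma<\lambda$, form an
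increasing continuous sequence with union $X$. By Claim \ref{reals} it remains
to show that each $Y_\gamma$ is $\sigma$-independent and that $X$ is not.

\step{Stage C} $Y_\gamma$ is $\sigma$-independent.

Let $x\in Y_\gamma$ and $M=\Sk(x\cup\{\gamma\})$. As $\gamma\notin x$, we can
define
\[
\beta_x=\min((M\cap\lambda)\setminus x),\qquad
\theta_x=\min((x\cup\{\lambda\})\setminus\beta_x).
\]
Then $x\cap\theta_x\subseteq\beta_x<\theta_x$ and $M\cap\beta_x\subseteq x$.
\begin{enumerate}
\item[$\oplus$] $\theta_x$ is a regular uncountable cardinal, and $\beta_x$
continues $x$ at $\theta_x$.
\end{enumerate}
[Why? As $\omega\subseteq x$, we have $\theta_x>\omega$. If $\theta_x$ were a
successor ordinal, its predecessor would lie in $x$ and be $\ge\beta_x$, which
is impossible. Suppose $\tau=\cf(\theta_x)<\theta_x$. Then $\tau\in x$, so
$\tau<\beta_x$, and $\Sk(x)$ contains a cofinal map $g:\tau\to\theta_x$. The
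least $i$ with $g(i)\ge\beta_x$ belongs to $M\cap\tau\subseteq x$. Hence
$g(i)\in x\cap\theta_x\subseteq\beta_x$, a contradiction. The second assertion
holds because $\Sk(x\cup\{\beta_x\})\subseteq M$.]

For $k<\omega$ and a Skolem term $t$ in $k+1$ variables, let $Y_{t,k}$ be the
set of $x\in Y_\gamma$ such that
\[
\beta_x=t(\alpha_{x,0},\dots,\alpha_{x,k-1},\gamma)\qquad\text{and}\qquad
\theta_x\in\Theta_k(x).
\]
These countably many sets cover $Y_\gamma$. Suppose $x,y\in Y_{t,k}$ satisfy
$\odot(a)$ for $m=k$. Then $\beta_x=\beta_y$. Moreover
$\theta_x\in\Theta_k(y)\subseteq y\cup\{\lambda\}$, so $\theta_y\le\theta_x$,
and by symmetry $\theta_x=\theta_y$. By $\oplus$, the sets $x,y$ are not apart
at $\theta_x$, so $\odot(b)$ fails. Hence $Y_{t,k}$ is $k$-independent.

\step{Stage D} Toward a contradiction, assume that $X$ is $\sigma$-independent.

Then for some $m$ there is a stationary $m$-independent set $S\subseteq X$. By
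pressing down $m$ times, we may assume that $\langle\alpha_{x,k}:k<m\rangle$ is
the same for all $x\in S$. Let $\Theta$ be the smallest set that includes the
common value of $\Theta_m(x)$ and satisfies
\[
\nu^+\in\Theta\text{ and }\cf(\nu)>\aleph_0\ \Longrightarrow\
\cf(\nu)\in\Theta.
\]
The set $\Theta$ is finite, since $\cf(\nu)<\nu^+$. Its least member is
$\aleph_1$, and $\Theta\subseteq\Sk(x)$ for every $x\in S$. For a contradiction
it is enough to prove:
\begin{enumerate}
\item[$\otimes$] some $x,y\in S$ are apart at every $\theta\in\Theta$.
\end{enumerate}

We shall treat the members of $\Theta$ in increasing order. To leave room for
the later ones, we use the following notion of size. Let $\Pi$ be the set of
functions $g$, defined on the regular uncountable cardinals $\sigma\le\lambda$,
with $g(\sigma)<\sigma$ for all $\sigma$. For an infinite cardinal
$\kappa\le\lambda$, call $T\subseteq S$ \emph{$\kappa$-large} if for every
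$g\in\Pi$ there are a countable $N\prec\mathfrak B$ and $g'\in\Pi\cap N$ such
that
\[
N\cap\lambda\in T\qquad\text{and}\qquad
g(\sigma)\le g'(\sigma)\text{ for all $\sigma>\kappa$ in the domain of }g.
\]
In verifying this we may replace $g$ by any pointwise larger member of $\Pi$.
\begin{enumerate}
\item[$\oplus_1$] $S$ is $\aleph_0$-large. A $\kappa$-large set is non-empty,
and is $\kappa'$-large whenever $\kappa\le\kappa'\le\lambda$.
\end{enumerate}
[Why? As $S$ is stationary, there is a countable $N\prec\mathfrak B$ with
$g\in N$ and $N\cap\lambda\in S$. The rest is immediate.]
\begin{enumerate}
\item[$\oplus_2$] If $T=\bigcup_{j<\kappa}T_j$ is $\kappa$-large, then some
$T_j$ is $\kappa$-large.
\end{enumerate}
[Why? Suppose $g_j$ witnesses that $T_j$ is not $\kappa$-large. Take $g\in\Pi$
with $g(\sigma)=\sup_jg_j(\sigma)$ for $\sigma>\kappa$. Then $g$ witnesses that
$T$ is not $\kappa$-large.]
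\begin{enumerate}
\item[$\oplus_3$] Suppose $T$ is $\kappa$-large, $\kappa<\theta\in\Theta$ and
$\alpha<\theta$. There are a $\theta$-large $U\subseteq T$ and ordinals
$\beta,b$ with $\alpha<\beta<b<\theta$ such that $\beta\in x$ and
$\delta_\theta(x)=b$ for all $x\in U$.
\end{enumerate}
[Why? The set $T'=\{x\in T:x\cap(\alpha,\theta)\ne\emptyset\}$ is
$\kappa$-large. Indeed, given $g$ we may assume $g(\theta)>\alpha$. If $N,g'$
are as in the definition for $T$, then $\theta\in N$, so
$g'(\theta)\in N\cap(\alpha,\theta)$. Now divide $T'$ into at most $\theta$
pieces according to $\min(x\cap(\alpha,\theta))$ and $\delta_\theta(x)$, and
apply $\oplus_1$ and $\oplus_2$.]

\step{Stage E} Proof of $\otimes$.

Let $\theta\in\Theta$. Put $\kappa=\max(\Theta\cap\theta)$, or
$\kappa=\aleph_0$ if $\theta=\aleph_1$. We prove the following.
\begin{enumerate}
\item[$\otimes_\theta$] Assume that $T^0,T^1\subseteq S$ are $\kappa$-large,
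and that for each $\sigma\in\Theta\cap\theta$ the function $\delta_\sigma$ is
constant on $T^0$ and on $T^1$, with different values. Then there are
$\theta$-large sets $U^0\subseteq T^0$ and $U^1\subseteq T^1$ such that:
\item[{}] $(a)\quad\delta_\theta$ is constant on $U^0$ and on $U^1$, with
different values
\item[{}] $(b)\quad$every $x\in U^0$ is apart from every $y\in U^1$ at
$\theta$.
\end{enumerate}
This suffices. Start with $T^0=T^1=S$, and apply $\otimes_\theta$ to the
members of $\Theta$ in increasing order. The two final sets are non-empty, and
any pair consisting of one member of each is as required in $\otimes$.

The statement $\otimes_\theta$ is symmetric in $T^0$ and $T^1$. By
$\boxplus(b)$ we can write $\theta=\nu^+$. Note that $\nu\in x$ for all
$x\in S$.

\step{Case 1} $\nu=\aleph_0$.

Apply $\oplus_3$ to $T^0$, obtaining $U^0$ and $b$. Then apply it to $T^1$ with
$\alpha=b$, obtaining $U^1$. Clause $(a)$ holds, and $(b)$ follows by $(*)_4$.

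\step{Case 2} $\nu$ is regular and uncountable.

Here $\kappa=\nu\in\Theta$. Let $a_\ell$ be the value of $\delta_\nu$ on
$T^\ell$. By symmetry assume $a_0<a_1$. For $\beta<\theta$ let
$\langle A^\beta_\varepsilon:\varepsilon<\nu\rangle$ be the $\lhd$-least
$\subseteq$-increasing sequence of sets of cardinality $<\nu$ with union
$\beta$.

By induction on $i<\nu$, use $\oplus_3$ to choose a $\theta$-large
$U_i\subseteq T^0$ and ordinals $\beta_i,b_i$ such that
$\sup_{j<i}b_j<\beta_i<b_i<\theta$, and such that $\beta_i\in x$ and
$\delta_\theta(x)=b_i$ for all $x\in U_i$. Next apply $\oplus_3$ to $T^1$ with
$\alpha=\sup_{i<\nu}b_i$. This gives a $\theta$-large $U^1$ and
$\beta'\in(\alpha,\theta)$ such that $\beta'$ belongs to all members of $U^1$
and $\delta_\theta$ is constant on $U^1$. Since $|A^{\beta'}_{a_1}|<\nu$, there
is $i$ with $\beta_i\notin A^{\beta'}_{a_1}$. Let $U^0=U_i$. Clause $(a)$
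holds.

Suppose $\beta$ continues both $x\in U^0$ and $y\in U^1$ at $\theta$. Then
$\beta_i<\beta'<\beta$. The least $\varepsilon$ with
$\beta_i\in A^\beta_\varepsilon$ lies in $\Sk(x\cup\{\beta\})\cap\nu$, so
$\varepsilon<a_0$ by $(*)_3$. Choose $\varepsilon'\in y\cap\nu$ with
$\varepsilon'\ge a_0$. As $\nu$ is regular, there is a least
$\varepsilon''<\nu$ with
\[
A^\beta_{\varepsilon'}\cap\beta'\subseteq A^{\beta'}_{\varepsilon''}.
\]
It lies in $\Sk(y\cup\{\beta\})$, so $\varepsilon''<a_1$ by $(*)_3$. Therefore
$\beta_i\in A^{\beta'}_{a_1}$, contrary to the choice of $i$. This proves
$(b)$.
\medskip

In the remaining cases $\nu$ is singular. Let
$\langle\nu_i:i<\cf(\nu)\rangle$, $\langle f_\beta:\beta<\theta\rangle$ be the
$\lhd$-least scale for $\nu$; see Fact \ref{facts}(1). It belongs to $\Sk(x)$
for every $x\in S$.

\step{Case 3} $\nu$ is singular and $\cf(\nu)=\aleph_0$.

For $y\in T^1$ choose $\alpha_y<\theta$ with
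$\langle\delta_{\nu_i}(y):i<\omega\rangle<^*f_{\alpha_y}$. By $\oplus_1$ and
$\oplus_2$ there is a $\theta$-large $U^1\subseteq T^1$ on which
$(\alpha_y,\delta_\theta(y))$ has a constant value $(\alpha,b)$. Apply
$\oplus_3$ to $T^0$ and the ordinal $\max\{\alpha,b\}$ to get $U^0$. Clause
$(a)$ holds.

Suppose $\beta$ continues both $x\in U^0$ and $y\in U^1$ at $\theta$. As
$x\cap\theta\subseteq\beta$, we have $\alpha<\beta$, so $f_\alpha<^*f_\beta$.
On the other hand, $(*)_3$ gives $f_\beta(i)\in y\cap\nu_i$, hence
$f_\beta(i)<\delta_{\nu_i}(y)$, for every $i<\omega$. So
$f_\beta<^*f_\alpha$, a contradiction. This proves $(b)$.

\step{Case 4} $\nu$ is singular and $\tau=\cf(\nu)>\aleph_0$.

Here $\tau\in\Theta$ and $\tau\le\kappa<\nu$. Let $a_\ell$ be the value of
$\delta_\tau$ on $T^\ell$, and by symmetry assume $a_0<a_1$. For $y\in T^1$
choose $i_y\in y\cap\tau$ with $i_y\ge a_0$. The pair
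$(i_y,\delta_{\nu_{i_y}}(y))$ has at most $\nu$ possible values. So it has a
constant value $(i,b)$ on some $\nu$-large $V^1\subseteq T^1$. Let
\[
V^0=\{x\in T^0:f_\alpha(i)>b\text{ for some }\alpha\in x\cap\theta\}.
\]
\begin{enumerate}
\item[$\oplus_4$] $V^0$ is $\kappa$-large.
\end{enumerate}
[Why? First, $\nu_i>\kappa$. Indeed, the least $j$ with $\nu_j>\kappa$ belongs
to every $x\in T^0$, so $j<a_0\le i$. Now let $g\in\Pi$. We may assume
$g(\nu_i)\ge b$. Let $N,g'$ be as in the definition of $\kappa$-largeness for
$T^0$, and put $x=N\cap\lambda$. The function $j\mapsto g'(\nu_j)$ belongs to
$N$. By elementarity there are $\alpha\in x\cap\theta$ and $j_0\in x\cap\tau$
such that $f_\alpha(j)>g'(\nu_j)$ for all $j\in[j_0,\tau)$. As $j_0<a_0\le i$,
we get $f_\alpha(i)>g'(\nu_i)\ge g(\nu_i)\ge b$. So $x\in V^0$.]

Suppose $\beta$ continues both $x\in V^0$ and $y\in V^1$ at $\theta$. Take
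$\alpha\in x\cap\theta$ with $f_\alpha(i)>b$. Then $\alpha<\beta$, so there is
a least $j_0<\tau$ such that $f_\alpha(j)<f_\beta(j)$ for all
$j\in[j_0,\tau)$. This $j_0$ lies in $\Sk(x\cup\{\beta\})$, so $j_0<a_0\le i$
by $(*)_3$. Hence $f_\beta(i)>b$. But $i\in y$, so $(*)_3$ applied to $y$ gives
$f_\beta(i)\in y\cap\nu_i$, and hence $f_\beta(i)<\delta_{\nu_i}(y)=b$. This
contradiction shows that $(b)$ holds for $V^0,V^1$.

Finally, both sets are $\nu$-large and $\nu<\theta$. Two applications of
$\oplus_3$, as in Case 1, shrink them to $\theta$-large sets $U^0,U^1$ that
also satisfy $(a)$.

This completes the proof of $\otimes_\theta$, and so of the claim.
\end{proof}

\begin{conclusion}\label{final}
1) Theorem \ref{main2} holds.

\noindent
2) Suppose $\lambda$ is regular, $\lambda=\lambda^{\aleph_0}$, and no cardinal
$\le\lambda$ is weakly inaccessible. Then $\INC(\lambda,\aleph_0)$ holds. In
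particular, under GCH it holds for every regular uncountable $\lambda$ below
the first inaccessible cardinal, if there is one, and for every regular
uncountable $\lambda$ otherwise.

\noindent
3) Suppose $\mu$ is an infinite cardinal such that every uncountably chromatic
graph has an uncountably chromatic subgraph with $<\mu$ nodes. Then some
cardinal $\le\mu$ is weakly inaccessible.
\end{conclusion}

\begin{proof}
For part (1), apply Claim \ref{models} to the stationary set given by Fact
\ref{facts}(2). Since $\lambda$ is regular, a subgraph with $<\lambda$ nodes is
contained in a member of the chain, so it is countably chromatic. For part (2),
argue in the same way with $\cS=[\lambda]^{\aleph_0}$. For part (3), if no
cardinal $\le\mu$ is weakly inaccessible, then part (1) applies to
$\lambda=\mu^+$ and contradicts the assumption on $\mu$.
\end{proof}

\end{document}
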